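# A backward stable Schur decomposition in nearly matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute a Schur decomposition of an arbitrary complex $n\times n$ matrix with backward error $\mathrm{poly}(n)\,u$, where $u$ is the unit roundoff, in nearly matrix multiplication time. Backward error $\delta$ therefore requires only $\log_2(1/\delta)+O(\log n)$ bits. The best previous bounds were $O(\log(n/\delta))$ bits in nearly cubic time and $O(\log^4(n/\delta)\log n)$ bits in nearly matrix multiplication time. The algorithm finds shifts by iterative refinement in the working precision and uses them in a recursively blocked QR iteration.

## 1. Introduction

An eigenvalue algorithm is *backward stable* if its backward error is at most $\mathrm{poly}(n)\,u\|A\|$. Demmel [9] recorded the problem of finding a stable algorithm for nonsymmetric matrices that converges globally and quickly. The Simons workshop report [1, §3.2] calls the corresponding precision, $\log(1/\delta)+c\log n$ bits, the "gold standard". Its Problem 3.3 asks for the weaker goal of $O(\log(n/\delta))$ bits in nearly cubic time.

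Colbrook [7] recently reached that weaker goal. His theorem requires $u\le(\delta/n)^C$ with a large constant $C$, so it guarantees a backward error of order $nu^{1/C}$.

Let $\omega$ be the exponent of matrix multiplication. Fix $\omega_0\in(\omega,3]$ and $\eta>0$, and write $L=\log(n/\delta)$.

| Source | Operations | Bits |
|---|---|---|
| Banks, Garza-Vargas, Kulkarni, Srivastava [3] | $O(n^{\omega_0}L^2)$ | $O(L^4\log n)$ |
| Banks, Garza-Vargas, Srivastava [4] | $\tilde O(n^3)$ | $\tilde O(L^2)$, partly $\tilde O(L^4)$ |
| Colbrook [7] | $O(n^3L^2)$ | $O(L)$ |
| Shah [16], Hermitian matrices only | $\tilde O(n^{\omega_0})$ | $\log_2\frac1\delta+O(\log n+\log\log\frac1\delta)$ |
| **This paper** | $O(n^{\omega_0}L+L^{1+\eta})$ | $\log_2\frac1\delta+O(\log n)$ |

The homotopy method of [2] uses $O(L)$ bits but is much slower. The deterministic algorithm of [8] assumes exact arithmetic.

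Throughout, $n\ge2$ and $\ell=\lceil\log_2(1/u)\rceil$.

**Theorem 1.** There are a constant $C=C(\omega_0,\eta)$ and a randomized floating-point algorithm with the following property. Given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$, and $u\le n^{-C}$, it returns $\hat Q$ and an upper triangular $T$ such that, for some unitary $Q$,
$$\|\hat Q-Q\|\le n^Cu,\qquad \|Q^*AQ-T\|\le n^Cu. \tag{1}$$
The output always satisfies (1). The expected number of operations is $O(n^{\omega_0}\ell+\ell^{1+\eta})$.

Rounding the input already causes an error of order $u$, so the dependence on $u$ in (1) is optimal. For Hermitian $A$, the theorem also removes the $\log\log(1/\delta)$ term from [16].

**Theorem 2.** A deterministic algorithm achieves (1) in $O(n^7\ell)$ operations, with an absolute constant $C$.

**Corollary 3.** Let $\|A\|\le1$ and $0<\delta<1$. With $3\log_2(1/\delta)+O(\log n)$ bits and the operation count of Theorem 1, one can compute $V$ and a diagonal $D$ such that, with probability at least $3/4$,
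$$\|A-VDV^{-1}\|\le\delta,\qquad \|V\|\|V^{-1}\|\le n^{O(1)}/\delta.$$

The constants are large, and we make no claim of practical efficiency.

**Approach.** Dereziński, Epperly, Needell and Xue [12] observe that the Kaczmarz method is unstable because it commits an error of order $u$ in each of many steps. Extending [14], they cure this by refinement in the working precision. A solver that merely halves the error becomes stable when it is applied repeatedly to a residual recomputed from the original data.

Our search for a shift $c$ has a similar structure. The analogue of the residual is the matrix $B-cI$, always recomputed from an unchanged $B$. A crude solver, using determinants with two correct digits, halves the uncertainty in $c$. The rounds of refinement add nothing to the backward error.

The analysis in [12] needs a conditioning hypothesis, which we avoid in two ways. When we refine toward one eigenvalue, a failure of the crude solver itself yields a backward stable eigenpair (§3). When we refine toward a cluster, a random perturbation of size $\mathrm{poly}(n)u$ makes failure unlikely (§§4–5). With the resulting shift, $O(n\ell)$ QR steps split the matrix near the middle (§6), and they can be executed in $O(n^{\omega_0}\ell)$ operations (§7).

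## 2. Model and conventions

Each real arithmetic operation or square root has relative error at most $u$. There is no overflow or underflow. The errors may depend arbitrarily on the computation so far. As in [3,16], we can draw an independent standard complex Gaussian, with relative error $O(u)$, at unit cost. As in [16], we do not emulate higher precision.

We write $x\lesssim y$ for $x\le n^Cy$, where $C$ depends only on $\omega_0$ and $\eta$. Such bounds are composed only a bounded number of times. We assume $u\le n^{-C}$ for a sufficiently large $C$. Norms are spectral unless marked, $\sigma_1\ge\sigma_2\ge\cdots$ are singular values, and $\kappa(X)=\|X\|\|X^{-1}\|$.

We use two published kernels [10,11], in the form stated in [16]. For order $m\le n$, each costs $O(m^{\omega_0})$ operations, and for some $\mu\lesssim1$:

- **Multiplication** satisfies $\|\mathrm{fl}(XY)-XY\|\le\mu u\|X\|\|Y\|$.
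- **QR factorization** of $Y$ returns $\hat Q$ and an upper triangular $R$ with $\|\hat Q-Q\|\le\mu u$ and $\|Q^*Y-R\|\le\mu u\|Y\|$ for some unitary $Q$.

Rectangular matrices are padded with zeros. We also use the backward stability of Givens QR and of back substitution [13].

A *split* of a matrix $B$ with error $\beta$ consists of $\hat Z$ and a block upper triangular $\hat B$ with two nonempty diagonal blocks, such that $\|\hat Z-Z\|\le\beta$ and $\|Z^*BZ-\hat B\|\le\beta$ for some unitary $Z$.

**Lemma 4.** Let $\|A\|\le1$ and $\|A_0-A\|\lesssim u$. Split $A_0$, and then its diagonal blocks recursively, with error $\beta\lesssim u$ until all blocks are scalars. Then (1) is achieved with $O(m^{\omega_0})$ further operations per block of order $m$. Every block has norm at most $\|A_0\|+n\beta$.

*Proof.* For each block form $\hat Q=\mathrm{fl}(\hat Z\,\mathrm{diag}(\hat Q_1,\hat Q_2))$ from the matrices of its two children. Let $Q$ be the corresponding product of exact unitaries. There are $n-1$ splits. So at the root $\|\hat Q-Q\|=O(n(\beta+\mu u))$, and $Q^*A_0Q$ is within $n\beta$ of an upper triangular matrix. Take $T$ to be the upper triangle of $\mathrm{fl}(\hat Q^*A\hat Q)$. Each split increases norms by at most $\beta$. ∎

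Let $B$ have order $m$ with $\|B\|\le2$, and put $p(z)=\det(B-zI)$. Let $|z|\le8$, with $z$ known up to an error $\lesssim u$. A QR factorization gives a triangular $R$ and a unitary $Q$ with
$$\|Q^*(B-zI)-R\|\le\varepsilon_0,\qquad \varepsilon_0\lesssim u.$$
We replace zero diagonal entries of $R$ by $u$ and absorb this in $\varepsilon_0$. We also take $\varepsilon_0/u$ larger than a suitable absolute constant. Let $\hat p(z)$ be the computed value of $\prod_i|R_{ii}|$. For Hessenberg $B$ it costs $O(m^2)$ operations.

**Lemma 5.** If $\sigma_{\min}(B-zI)\ge200m\varepsilon_0$, then $\hat p(z)$ and $|p(z)|$ agree within a factor $1.01$.

*Proof.* Each ratio $\sigma_i(R)/\sigma_i(B-zI)$ lies within $1/(200m)$ of $1$. Forming the product adds relative error $O(mu)$. ∎

## 3. Refining one eigenvalue: proof of Theorem 2

Let $B$ have order $m\ge2$ and $\|B\|\le2$. The search below is in the tradition of Weyl's subdivision method; compare also [4, Part III].

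**Probing a point $z$.** Compute $R$ and $\hat p(z)$. Solve $Rx_j=e_j$ for every $j$ by back substitution. After enlarging $\varepsilon_0$, the computed vectors satisfy $(R+E_j)\hat x_j=e_j$ with $\|E_j\|\le\varepsilon_0$. Put $\tau=1000m^2\varepsilon_0$. The probe *hits* if some computed norm $\|\hat x_j\|$ is at least $1/\tau$.

After a hit,
$$\|(B-zI)\hat x_j\|\le1+2\varepsilon_0\|\hat x_j\|\le3\tau\|\hat x_j\|.$$
The unitary factor in a QR factorization of $\hat x_j$ then splits off a $1\times1$ block with error $\lesssim u$.

If there is no hit, the matrix $\hat X=(\hat x_1,\dots,\hat x_m)$ satisfies $\|\hat X\|\le2\sqrt m/\tau$ and $\|R\hat X-I\|\le1/2$. Hence $\sigma_{\min}(R)\ge\tau/(4\sqrt m)$, so $\sigma_{\min}(B-zI)\ge200m\varepsilon_0$ and Lemma 5 applies.

**Refinement.** We maintain a pair $(c,\rho)$ such that some eigenvalue lies within $\rho$ of $c$, starting from $(0,2)$. We stop at the first hit. Consider a round without hits.

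First probe $c$. Since it does not hit, $\rho\ge\sigma_{\min}(B-cI)\ge200m\varepsilon_0$. Put $r=\rho/(8m)$ and compute the candidates
$$c'=c+\tfrac r2(a+\mathrm ib),\qquad a,b\in\mathbb Z,\quad |a|,|b|\le16m.$$
Their rounding errors are below $r/10$, so some candidate is within $r/2$ of an eigenvalue.

Let $k$ be the power of two in $(m,2m]$. The $k$th roots of unity $\zeta$ can be computed with error $\lesssim u$ by square roots and products. Probe each $c'$ and all points $c'+r\zeta$. Accept $c'$ if
$$\max_\zeta\hat p(c'+r\zeta)\ge1.6\,\hat p(c').$$
To analyze this test, write $q(w)=p(c'+rw)/p(c')=1+\sum_{j=1}^mq_jw^j$.

- Suppose an eigenvalue is within $r/2$ of $c'$. Then $q$ has a zero of modulus at most $1/2$, and Cauchy–Schwarz gives $\sum_{j\ge1}|q_j|^2\ge3$. By discrete Parseval, the mean of $|q(\zeta)|^2$ is at least $4$. As $2/1.01^2>1.6$, the candidate is accepted.
- Suppose no eigenvalue is within $\rho/2=4mr$ of $c'$. Then $|q(\zeta)|\le(1+\frac1{4m})^m<1.3$, and the candidate is rejected.

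So some candidate is accepted, and any accepted $c'$ lets us continue with $(c',\rho/2)$.

A round without hits has $\rho\ge u$, so a hit occurs within $\ell+O(1)$ rounds. Each round uses $O(m^3)$ probes of cost $O(m^3)$. Performing $n-1$ such splits and applying Lemma 4 proves Theorem 2. ∎

## 4. Regularization at the level of rounding errors

Call $B$ *$\Delta$-simple* if $B+E$ has distinct eigenvalues whenever $\|E\|\le\Delta$. This property is invariant under shifts and unitary similarities. A perturbation of norm $\beta$ reduces $\Delta$ by at most $\beta$. The diagonal blocks of a $\Delta$-simple block triangular matrix are $\Delta$-simple.

Gaussian regularization is the starting point of [3], where a perturbation of size $\gamma$ gives robustness at level $\gamma^5/\mathrm{poly}(n)$. We need a level linear in $\gamma$. The next lemma is a tube estimate of the type studied in [6], and we prove it directly.

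**Lemma 6.** Let $G$ have independent standard complex Gaussian entries. For all $A$ and all $\gamma,t>0$, the matrix $A+\gamma G$ fails to be $t\gamma$-simple with probability at most $70n^6t$.

*Proof.* Let $P(G)$ be the discriminant of the characteristic polynomial of $A+\gamma G$. It is a nonzero polynomial of degree at most $n^2$ in $n^2$ variables. Put $F=\ln|P|$ and
$$W(G)=\max_{|E_{ij}|\le2t}F(G+E)-F(G)\ge0.$$
In the failure event, $P(G+E)=0$ for some $E$ with all $|E_{ij}|\le t$. The polynomial $w\mapsto P(G+2wE)$ then vanishes at $1/2$, and Jensen's formula gives $W(G)\ge\ln2$.

Put $s=8n^2t$, and let $\Theta$ have independent entries uniform on the unit circle. The function $F$ is subharmonic in each variable. So $F(G+E)$ is at most the Poisson integral of $F$ over the torus $G+s\Theta$. For $|E_{ij}|\le2t$, the Poisson kernel has mean one and is at most $\big(\frac{4n^2+1}{4n^2-1}\big)^{n^2}\le2$. Therefore
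$$W(G)\le2\,\mathbb E_\Theta|F(G+s\Theta)-F(G)|.$$

A standard complex Gaussian $g$ has density at most $1/\pi$, so $\mathbb E|g-a|^{-1}\le3$ for every $a$. Integrating along a segment gives, for $|\zeta|=1$,
$$\mathbb E\,\big|\ln|g+s\zeta-a|-\ln|g-a|\big|\le3s.$$
Pass from $G$ to $G+s\Theta$ one entry at a time, factoring $P$ in that entry into at most $n^2$ linear factors. This gives $\mathbb EW\le2\cdot n^2\cdot n^2\cdot3s=48n^6t$. Markov's inequality finishes the proof. ∎

The next lemma applies Koebe's theorem to a rank-one pencil, as in [8, §2].

**Lemma 7.** Let $B$ be $\Delta$-simple of order $m\ge2$, with eigenvalues $\lambda_i$, spectral projectors $\Pi_i$ and gaps $g_i=\min_{j\ne i}|\lambda_i-\lambda_j|$. Then $\|\Pi_i\|\le4g_i/\Delta$, and in particular $g_i\ge\Delta/4$. If $d_1\le d_2\le\cdots$ are the distances from $z$ to the eigenvalues, then
$$\sigma_{\min}(B-zI)\ge\frac{\Delta}{8m}\cdot\frac{d_1}{d_2}. \tag{2}$$

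*Proof.* Let $x,y$ be unit right and left eigenvectors for $\lambda_i$. On the disc $|w|<\Delta$, the eigenvalues of $B+wyx^*$ form holomorphic branches $\lambda_j(w)$ that never meet. Also $|\lambda_i'(0)|=1/|y^*x|=\|\Pi_i\|$.

The characteristic polynomial is affine in $w$. So a number $z_0$ that is an eigenvalue for two values of $w$ is an eigenvalue for all $w$, and some branch is identically $z_0$. That branch is not $\lambda_i$, hence $\lambda_i$ omits $z_0$. It follows that $\lambda_i$ is injective and omits $\lambda_j(0)$ for $j\ne i$. Koebe's quarter theorem gives $g_i\ge\Delta\|\Pi_i\|/4$.

For (2), order the eigenvalues by distance from $z$. Then $g_1\le2d_2$, and $g_i\le2d_i$ for $i\ge2$. Thus
$$\|(B-zI)^{-1}\|\le\sum_i\frac{\|\Pi_i\|}{d_i}\le\frac{8m}\Delta\cdot\frac{d_2}{d_1}.\qquad∎$$

Inequality (2) involves only a ratio of distances. This lets us work at every scale without further loss of precision.

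## 5. Refining a shift

From here to the end of §7 we assume $\ell\le n^{7/\eta}$, so that $\ell\lesssim1$. Theorem 2 will cover the other case.

Call a matrix *$k$-spread* if, for some $0<\rho\le1/8$:

- at least $k$ eigenvalues have modulus at most $\rho$;
- at least $k$ have modulus greater than $8\rho$;
- at least two have modulus at most $100\rho$.

**Lemma 8.** Let $H$ be upper Hessenberg of order $m\ge2$, with $\|H\|\le2$. Suppose $H$ is $\Delta$-simple with $\Delta\ge C_1n^3\varepsilon_0$, where $C_1$ is a large absolute constant. In $O(m^2\ell\log n)$ operations one can compute $65^2$ numbers such that the following holds with probability at least $1-1/(10n)$. All have modulus at most $7$, and for one of them, $c'$, the matrix $H-c'I$ is $\lceil m/10^4\rceil$-spread.

*Proof.* Let $\nu(c,r)$ be the fraction of eigenvalues in the closed disc $D(c,r)$. We maintain $\nu(c,r)>1/2$, starting from $(c,r)=(0,2)$. The disc then contains two eigenvalues, so $r\ge\Delta/8$ and $|c|\le4$. Compute the candidates
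$$c'=c+\tfrac r{32}(a+\mathrm ib),\qquad a,b\in\mathbb Z,\quad|a|,|b|\le32.$$
Their rounding errors are below $r/200$. So the discs $D(c',r/32)$ cover $D(c,r)$, and $|c'-c|\le3r/2$.

*A crude count.* For $\zeta$ uniform on the unit circle, put
$$Y=\frac1m\log_2\left|\frac{p(c'+r\zeta/2)}{p(c'+r\zeta/4)}\right|,\qquad p(z)=\det(H-zI).$$
Jensen's formula gives
$$\nu(c',r/4)\le\mathbb EY\le\nu(c',r/2).$$
Moreover $Y$ is an average of terms $\log_2|(a-2\zeta)/(a-\zeta)|$ with $a\in\mathbb C$. These have uniformly bounded $L^2$ norm, since they are uniformly bounded for $|a|\ge4$ and have only logarithmic singularities otherwise.

A *vote* draws $S$ samples $\zeta=g/|g|$, with $g$ Gaussian, and evaluates $Y$ using $\hat p$. It says yes if the average is at least $2/3$. This is a comparison of two products, so no logarithm is computed.

For suitable absolute constants $S$ and $C_2$, the following both hold with probability at least $0.9$:

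- the exact average is within $1/24$ of $\mathbb EY$, by Chebyshev's inequality;
- all $2S$ sample points are at distance at least $r/(C_2m)$ from the spectrum, by a union bound.

At every sample point $d_2\le3r$. In this event, (2) therefore gives $\sigma_{\min}(H-zI)\ge\Delta/(24C_2m^2)\ge200m\varepsilon_0$. By Lemma 5, the computed average is within $1/24+1/50<1/12$ of $\mathbb EY$. Thus the vote is yes if $\nu(c',r/4)\ge3/4$, and no if $\nu(c',r/2)\le1/2$.

Accept $c'$ if a majority of $O(\log n)$ independent votes say yes. The good events depend only on the exact samples, so Chernoff's bound applies regardless of rounding. Each decision is then wrong with probability at most any prescribed power of $1/n$.

*Refinement.* If some candidate $c'$ is accepted, continue with $(c',r/2)$. Otherwise return all the candidates. Since $r\ge\Delta/8\ge u$, at most $\ell+2$ rounds occur if no decision is wrong, and we abort beyond that number. As $\ell\lesssim1$, all decisions are right with probability at least $1-1/(10n)$.

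On return, put $\rho=r/32$. By the covering property, some candidate has $\nu(c',\rho)\ge1/(2\cdot65^2)>10^{-4}$. It was rejected, so $\nu(c',8\rho)<3/4$. Finally, $D(c',100\rho)$ contains $D(c,r)$ and hence two eigenvalues. ∎

## 6. QR steps with a fixed shift split near the middle

Rounding turns a matrix power into a product of differently perturbed factors. We first show that such a product retains a spectral gap, using the classical block cyclic embedding.

**Lemma 9.** Let $B$ have order $m$ and exactly $k$ eigenvalues in $|z|<\rho$, where $0<k<m$ and $\rho\le1$. Suppose $\sigma_{\min}(B-zI)\ge2\varepsilon$ on $|z|=\rho$. If $\|E_t\|\le\varepsilon$ for all $t$ and $P=(B+E_N)\cdots(B+E_1)$, then
$$\sigma_{m-k+1}(P)\le\rho^N/\varepsilon,\qquad\sigma_{m-k}(P)\ge\varepsilon\rho^N.$$

*Proof.* Define
$$\mathcal C(x_0,\dots,x_{N-1})=\big((B+E_N)x_{N-1},\,(B+E_1)x_0,\dots,(B+E_{N-1})x_{N-2}\big).$$
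When all $E_t=0$, this operator is unitarily similar to $\bigoplus_{\zeta^N=1}\zeta B$. Hence in general $\sigma_{\min}(z-\mathcal C)\ge\varepsilon$ on $|z|=\rho$.

Given $x_0$, set $x_t=z^{-1}(B+E_t)x_{t-1}$. The only nonzero block of $(z-\mathcal C)x$ is $z^{1-N}(z^N-P)x_0$. Therefore
$$\|(w-P)^{-1}\|\le\frac1{\varepsilon\rho^N}\qquad\text{on }|w|=\rho^N.$$
The same holds with $sE_t$ in place of $E_t$ for $0\le s\le1$. So $P$, like $B^N$, has exactly $k$ eigenvalues inside this circle.

On the inner invariant subspace, $P$ acts as $\frac1{2\pi\mathrm i}\oint w(w-P)^{-1}dw$, which has norm at most $\rho^N/\varepsilon$. On the outer one, its inverse acts as $-\frac1{2\pi\mathrm i}\oint w^{-1}(w-P)^{-1}dw$, which has norm at most $1/(\varepsilon\rho^N)$. The min–max principle gives both claims. ∎

An *$\varepsilon$-QR sequence* from $B_0$ consists of unitary upper Hessenberg matrices $Q_t$ and upper triangular matrices $R_t$, for $1\le t\le N$, with
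$$\|Q_t^*B_{t-1}-R_t\|\le\varepsilon,\qquad B_t:=Q_t^*B_{t-1}Q_t. \tag{3}$$
Then $B_{t-1}$ is within $\varepsilon$ of $Q_tR_t$, and $B_t$ is within $\varepsilon$ of $R_tQ_t$. Both products are Hessenberg. Put $h_{t,i}=|(B_t)_{i+1,i}|$. The block of $B_t$ in rows $>i$ and columns $\le i$ has norm at most $h_{t,i}+2\varepsilon$.

Products of subdiagonal entries serve as a potential in [4]. In the next proof they serve as a diagonal scaling.

**Lemma 10.** Let $B_0$ have order $m$ and $\|B_0\|\le9$, and let $0<\varepsilon\le1/(100m)$. Suppose $B_0$ is $k$-spread, $k\ge1$, and $\Delta$-simple with $\Delta\ge6000m^2\varepsilon$. Put $j=\lfloor(k-1)/4\rfloor$. Every $\varepsilon$-QR sequence of length $N\ge9m\log_2(1/\varepsilon)$ has
$$h_{t,i}<\theta:=100m\varepsilon\qquad\text{for some }0\le t\le N\text{ and }j<i<m-j.$$

*Proof.* Suppose not. Let $J=\{j+1,\dots,m-j\}$, which has at least two elements because $m\ge2k$. Consider the principal submatrix
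$$X=(R_N\cdots R_1)[J,J]=R_N[J,J]\cdots R_1[J,J].$$
We derive incompatible bounds on $\kappa(X)$.

*Lower bound.* Put $Z_t=Q_1\cdots Q_t$. By (3), $Z_tR_tZ_{t-1}^*=B_0+E_t$ with $\|E_t\|\le\varepsilon$. So $R_N\cdots R_1$ has the same singular values as $P=(B_0+E_N)\cdots(B_0+E_1)$.

Take $\rho$ from the definition of $k$-spread. Choose $\rho_1\in(\rho,2\rho)$ and $\rho_2\in(4\rho,8\rho)$ at distance at least $\rho/(3m)$ from all eigenvalue moduli. On the circles with these radii, $d_1\ge\rho/(3m)$ and $d_2\le108\rho$. By (2), on both circles
$$\sigma_{\min}(B_0-zI)\ge\frac{\Delta}{2592m^2}\ge2\varepsilon.$$
Lemma 9 gives $\sigma_k(P)\ge\varepsilon\rho_2^N$ and $\sigma_{m-k+1}(P)\le\rho_1^N/\varepsilon$.

We obtain $X$ by deleting $2j$ rows and $2j$ columns. By interlacing,
$$\|X\|\ge\sigma_{4j+1}(P)\ge\sigma_k(P),\qquad \sigma_{\min}(X)\le\sigma_{m-2j}(P)\le\sigma_{m-k+1}(P).$$
Hence
$$\kappa(X)\ge\varepsilon^22^N. \tag{4}$$

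*Upper bound.* Let $r_{t,i}=|(R_t)_{ii}|$ and $s_{t,i}=|(Q_t)_{i+1,i}|$. The subdiagonals of $Q_tR_t$ and $R_tQ_t$ give
$$|s_{t,i}r_{t,i}-h_{t-1,i}|\le\varepsilon,\qquad|s_{t,i}r_{t,i+1}-h_{t,i}|\le\varepsilon. \tag{5}$$
By assumption $h_{t,i}\ge\theta$ for $j<i<m-j$. So $r_{t,i}\ge\theta/2$ for all $i\in J$, and
$$\left|\ln\frac{r_{t,i+1}\,h_{t-1,i}}{r_{t,i}\,h_{t,i}}\right|\le\frac3{100m}\qquad(j<i<m-j). \tag{6}$$

Put $\xi=\theta/4000$. Let $D_t$ be diagonal with entries $\prod_{j<l<i}(\xi h_{t,l})$ for $i\in J$, and set $S_t=D_t^{-1}R_t[J,J]D_{t-1}$. The quotient in (6) is the ratio of the moduli of consecutive diagonal entries of $S_t$. So the diagonal part of $S_t$ has condition number at most $e^{0.03}$.

Since $\|R_t\|\le10$, for $d\ge1$ we have
$$\frac{|(S_t)_{i,i+d}|}{|(S_t)_{ii}|}=\frac{|(R_t)_{i,i+d}|}{r_{t,i}}\prod_{l=i}^{i+d-1}\xi h_{t-1,l}\le\frac{20}\theta(10\xi)^d.$$
Summing over superdiagonals gives $S_t=\mathrm{diag}(S_t)(I+F_t)$ with $\|F_t\|\le0.1$. Therefore $\kappa(S_t)\le\frac{11}9e^{0.03}<\frac43$.

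Each factor $\xi h_{t,l}$ lies in $[\varepsilon^2,1]$, so $\kappa(D_t)\le\varepsilon^{-2m}$. From $X=D_NS_N\cdots S_1D_0^{-1}$ we obtain
$$\kappa(X)\le\varepsilon^{-4m}(4/3)^N.$$
With (4), this gives $(3/2)^N\le\varepsilon^{-4m-2}\le\varepsilon^{-5m}$. That is false, because $9\log_2(3/2)>5$. ∎

## 7. Hessenberg reduction and QR steps by fast multiplication

We now apply recursively the accumulation of local transformations used in multishift QR [5].

Partition a matrix $X$ of order $m$ into $M=\lceil m/b\rceil$ block rows and columns of size $b$, the last possibly smaller. A *chase* with $N$ sweeps is a prescribed set of moves $(t,i)$, with $1\le t\le N$ and $2\le i\le M$, taken in lexicographic order.

Move $(t,i)$ replaces $X$ by $U^*XV$, where $U$ and $V$ are unitary and act only on blocks $i-1,i$. It annihilates a prescribed *target* block $(i,j)$, and is of one of two kinds.

- **(a)** Here $i-4\le j\le i-2$. The matrix $U$ is the Q-factor of the stacked blocks $X_{i-1,j}$ and $X_{ij}$, and $V=U$.
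- **(b)** Here $b=1$ and $j=i-1$. The matrix $V$ is the $U$ of move $(t-1,i)$, or $I$ if $t=1$. The matrix $U$ is the Q-factor of the stacked entries $(XV)_{i-1,j}$ and $(XV)_{ij}$.

A move reads only its *window*, the principal submatrix on blocks $\max(1,i-4),\dots,i$.

In floating point, each computed $\hat U$ comes with a nearby exact unitary $U$. Applying these exact unitaries to the exact input, in lexicographic order, defines the *ideal iterates*. Doing the same, but setting the target to zero after each move, defines the *cleaned iterates*.

**Lemma 11.** Let $\|X\|\le9$, with $X$ given up to an error $\lesssim u$, and let $N\lesssim1$. A chase can be executed in $O(\lceil N/M\rceil m^{\omega_0})$ operations so that the following hold with errors $\lesssim u$.

1. Each move reads the window of the ideal iterate.
2. The final ideal iterate and the product of all the $U$'s are computed.
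3. Each cleaned iterate equals the ideal iterate.

*Proof.* *Reordering.* Give move $(t,i)$ the coordinates $(t,s)$ with $s=i+5t$, and partially order the moves coordinatewise. Lexicographic order extends this partial order. If two moves are incomparable, say $t<t'$ and $s>s'$, then $i-i'>5$, so their windows are disjoint. Exchanging two such consecutive moves changes neither their product nor the window either one reads. Any two linear extensions are connected by such exchanges. We may therefore use any linear extension.

*Recursion.* A *tile* of width $w$, a power of two, is the set of moves in a $w\times w$ square of the $(t,s)$ lattice. Let $K$ be the smallest index interval containing its windows. It consists of at most $6w$ blocks.

Given an approximation to $X[K,K]$, we compute the tile's accumulated left and right factors as follows. If $w=1$, perform the move. Otherwise process the four quadrants in lexicographic order. For each nonempty quadrant, recurse on a copy of its principal submatrix. Then update $X[K,K]$ and the two accumulated factors by fast multiplication. This is valid because all factors in the tile are the identity outside $K$.

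The cost satisfies $f(w)\le4f(w/2)+O((wb)^{\omega_0})$. Since $\omega_0>2$, we get $f(w)=O((wb)^{\omega_0})$. A batch of $M$ sweeps fits in a tile of width $O(M)$. We process the batches in order, updating the whole matrix after each.

*Errors.* Let $\alpha(w)$ bound the errors in the factors of a tile, relative to the products of the exact unitaries. Then $\alpha(1)\le\mu u$ and $\alpha(w)\le5\alpha(w/2)+O(\mu u)$. So $\alpha(w)=O(w^3\mu u)$.

Exact unitaries preserve the norm of an existing error. Each update of a working copy therefore adds $O(m^3\mu u)$ to its error. The data read by any move have passed through $O(N+\log m)$ updates. This proves claims 1 and 2.

By claim 1 and the QR kernel, the target of the ideal iterate has norm $\lesssim u$ just after each move. Let $F$ be the ideal iterate minus the cleaned one. After a move, the new $F$ agrees with $U^*FV$ off the target, and with the ideal iterate on the target. So $\|F\|_F$ grows by at most the Frobenius norm of that target. Summing over at most $NM$ moves proves claim 3. ∎

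The next lemma uses bandwidth halving, which goes back to Schönhage [15]. Its stability for Hermitian matrices is analyzed in [17].

**Lemma 12.** If $\|B\|\le2$, then in $O(m^{\omega_0}\log m)$ operations one can compute a Hessenberg $H$ and a matrix $\hat W$ with $\|\hat W-W\|\lesssim u$ and $\|W^*BW-H\|\lesssim u$ for some unitary $W$.

*Proof.* Say that $X$ has bandwidth $q$ if its blocks satisfy $X_{ij}=0$ for $i>j+q$. Bandwidth $1$ for block size $2b$ implies bandwidth $3$ for block size $b$. Start with a power of two $b\ge m$ and halve it repeatedly. It suffices to reduce bandwidth $q$ to $q-1$ for $q\in\{3,2\}$.

Use moves of kind (a). For $1\le t\le M-q$, sweep $t$ has the targets
$$(t+q,\,t),\quad(t+2q,\,t+q-1),\quad(t+3q,\,t+2q-1),\ \dots$$
for as long as the row index is at most $M$.

Consider the cleaned iterates. At a move with target $(i,j)$, block rows $i-1$ and $i$ vanish to the left of column $j$, so the row operation creates no fill outside the band. The column operation creates only the block $(i+q,i-1)$, which is the next target. Hence after sweep $t$ the first $t$ block columns have bandwidth $q-1$, and the others have bandwidth $q$.

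By Lemma 11, setting the computed entries outside the final band to zero costs an error $\lesssim u$. The errors of the $O(\log m)$ chases add. ∎

**Lemma 13.** There is an $\varepsilon$ with $u\le\varepsilon\lesssim u$ for which the following holds. Let $H$ be Hessenberg with $\|H\|\le2$, let $|c|\le7$, and let $N=9m\ell$. In $O(m^{\omega_0}\ell)$ operations one can compute all $h_{t,i}$ of an $\varepsilon$-QR sequence of length $N$ from $H-cI$, and then any one product $Z_t=Q_1\cdots Q_t$, with errors $\lesssim u$.

*Proof.* Run $N+1$ full sweeps of kind (b) on $B_0=H-cI$. Put $Q_0=I$ and $Q_t=U_{t,2}\cdots U_{t,m}$, which is unitary and upper Hessenberg. Sweep $t$ maps $X$ to $Q_t^*XQ_{t-1}$. So the ideal iterate after sweep $t$ is $Q_t^*B_{t-1}$.

The cleaned iterate $R_t$ after sweep $t$ is triangular. Indeed, the first sweep removes the subdiagonal, and each later move creates and removes only the entry $(i,i-1)$. Claim 3 of Lemma 11 gives (3).

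The number $s_{t,i}$ is the modulus of the $(i+1,i)$ entry of $U_{t,i+1}$. The number $r_{t,i+1}$ is read by move $(t+1,i+1)$ with error $\lesssim u$, because the earlier moves of that sweep act on indices at most $i$. So (5) yields $h_{t,i}$ for $t\ge1$. The values $h_{0,i}$ are read from $H$.

To form $Z_t$, repeat the tile accumulation with the stored factors of the first $t$ sweeps. ∎

## 8. Proof of Theorem 1

If $\ell>n^{7/\eta}$, use Theorem 2, at cost $O(n^7\ell)=O(\ell^{1+\eta})$. Assume from now on that $\ell\le n^{7/\eta}$.

**One split.** Given $B$ of order $m\ge2$, put $k=\lceil m/10^4\rceil$ and $j=\lfloor(k-1)/4\rfloor$.

1. Compute $H$ and $\hat W$ by Lemma 12.
2. Compute the $65^2$ shifts of Lemma 8.
3. Apply Lemma 13 to each shift, always starting from the same $H$.
4. Select the shift, the time $t$ and the index $j<i<m-j$ with the smallest computed $h_{t,i}$.
5. Return $\hat Z=\mathrm{fl}(\hat W\hat Z_t)$, and $\mathrm{fl}(\hat Z^*B\hat Z)$ with the block in rows $>i$ and columns $\le i$ set to zero.

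Both diagonal blocks have order at least $j+1\ge m/40000$. The cost is $O(m^{\omega_0}\ell+m^2\ell\log n)$.

Suppose $\|B\|\le3/2$, all shifts have modulus at most $7$, and some admissible $h_{t,i}$ is below $100m\varepsilon$. By Lemmas 12 and 13, the result is then a split with error at most some $\beta\lesssim u$. We take $\beta$ to bound the error in Lemma 12 as well.

The bounds $\varepsilon_0$, $\varepsilon$ and $\beta$ do not depend on any simplicity parameter. We may therefore define
$$\Delta=\max(C_1,6000)\,n^3\max(\varepsilon_0,\varepsilon,\beta)\lesssim u.$$
If $\|B\|\le3/2$ and $B$ is $2\Delta$-simple, then $\|H\|\le2$ and $H$ is $\Delta$-simple. By Lemmas 8 and 10, the split has error at most $\beta$ with probability at least $1-1/(10n)$.

**One attempt.** Put $\gamma=2800n^6\Delta\lesssim u$ and $A_0=\mathrm{fl}(A+\gamma G)$. By Lemma 6, $A+\gamma G$ is $4\Delta$-simple with probability at least $0.9$. Also $\|G\|_F\le10n$ with probability at least $0.99$. When both hold, $A_0$ is $3\Delta$-simple and $\|A_0-A\|\lesssim u$.

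Split $A_0$ recursively. Since $n\beta\le\Delta$, every block is $2\Delta$-simple and has norm at most $3/2$, provided the earlier splits succeeded. A union bound over the $n-1$ splits and Lemma 4 give (1) with probability at least $0.79$.

We abort an attempt if it meets an undefined operation. The splits are always balanced, so the block orders satisfy $\sum m^{\omega_0}=O(n^{\omega_0})$ and $\sum m^2=O(n^2)$. Every attempt therefore costs $O(n^{\omega_0}\ell)$.

**Verification.** Check that $\|\hat Q\|_F\le2\sqrt n$. Then compute the Frobenius norms of $\hat Q^*\hat Q-I$ and $\hat Q^*A\hat Q-T$, with errors $\lesssim u$. Accept if both are below a threshold $\lesssim u$ that every successful attempt meets. Otherwise start again.

An accepted output satisfies (1), with $Q$ the unitary polar factor of $\hat Q$ and a larger constant $C$. The expected number of attempts is less than two. ∎

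## 9. Proof of Corollary 3

Take $u\le\delta^3n^{-C'}$ with $C'$ sufficiently large. Put $\gamma=\delta/(20n)$, $\Delta'=\gamma/(1400n^6)$ and $A'=A+\gamma G$. With probability at least $0.89$, we have $\|A'-A\|\le\delta/2$ and $A'$ is $2\Delta'$-simple. Apply Theorem 1 to $\mathrm{fl}(A')/2$ and rescale. The resulting $T$ is $\Delta'$-simple, with $\|T\|\le2$.

Let $D=\mathrm{diag}(T)$, and let $X$ be unit upper triangular with $TX=XD$. The projector $\Pi_i$ is the product of column $i$ of $X$ and row $i$ of $X^{-1}$. Both have norm at least $1$, hence at most $\|\Pi_i\|$. Lemma 7 gives $\|X\|,\|X^{-1}\|\lesssim1/\delta$.

For $i<j$ we have
$$x_{ij}=\frac{\sum_{k>i}t_{ik}x_{kj}}{t_{jj}-t_{ii}}.$$
Evaluate these formulas recursively by quadrants. Complete the two lower quadrants, add their contributions to the sums for the upper two by fast multiplication, and complete the upper two. The cost is $O(n^{\omega_0})$. Each sum has error $\lesssim u\|\hat X\|$, so $E=T\hat X-\hat XD$ satisfies $\|E\|\lesssim u\|\hat X\|$.

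Write $\hat X=X(I+F)$ with $F$ strictly upper triangular. Then $DF-FD=X^{-1}E$, so
$$|F_{ij}|\le\|\Pi_i\|\|E\|/g_i\le4\|E\|/\Delta'.$$
Thus $\|F\|\lesssim u\delta^{-2}(1+\|F\|)$, which forces $\|F\|\le1/2$.

Put $V=\mathrm{fl}(\hat Q\hat X)$. Then $\|V-Q\hat X\|\lesssim u/\delta$, and therefore $\|V^{-1}\|\lesssim1/\delta$ and $\|A'V-VD\|\lesssim u/\delta$. Hence $\|A'-VDV^{-1}\|\lesssim u/\delta^2$, which is at most $\Delta'\le\delta/2$ by the choice of $u$.

Finally, normalize the columns of $V$. In floating point this is an exact column scaling of a matrix that obeys the same bounds. The matrix $VDV^{-1}$ is $\Delta'$-simple, so Lemma 7 bounds the rows of $V^{-1}$ by $O(1/\Delta')$. Thus $\kappa(V)\lesssim1/\delta$. ∎
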